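\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{mathtools, amssymb}
\usepackage[paper=a4paper, margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\KK{\mathbb{K}}
\def\floor#1{\left\lfloor#1\right\rfloor}
\def\ceil#1{\left\lceil#1\right\rceil}
\DeclareMathOperator{\Der}{Der}

\title[Polynomial evaluation at many points]{Polynomial evaluation at many points:\\ optimal nonscalar bounds\\ beyond counting parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

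\begin{document}

\begin{abstract}
We prove that evaluating a general complex polynomial of degree $d$ at $M$ points takes $\Theta(\sqrt{dM}+M\log d)$ nonscalar operations. This closes the gap between the bound of Paterson and Stockmeyer for one point and the degree bound of Strassen for $d$ points. We also show that these costs add up, within an absolute constant, for independent general polynomials of arbitrary degrees. In particular, the direct sum conjecture for nonscalar complexity holds for such polynomials up to a constant factor. The proof applies Macaulay's growth theorem to powers of the tangent space of a circuit. As further applications, we obtain optimal lower bounds for compositions of polynomials and for the number of neurons in networks of unrestricted depth that represent additive functions.
\end{abstract}

\maketitle
\vspace{-1.2em}
\begin{flushright}
\small{\itshape ``Cheaper by the dozen.''}\par\smallskip
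-- Proverb
\end{flushright}

\section{Introduction}
\label{sec:intro}

One of the oldest problems of algebraic complexity is \emph{polynomial evaluation with preconditioning}. A polynomial $f\in\CC[x]$ is known in advance, any amount of work on its coefficients is free, and we ask how many operations are needed once the argument is given. The study of this problem goes back to Motzkin \cite{Mot55} and Belaga \cite{Bel58}. A standard measure of cost is the \emph{nonscalar complexity} $L$, in which linear operations are free and only multiplications and divisions of nonconstant quantities are counted. For an introduction to the subject, we refer to \cite{BCS97}.

This article is about evaluating $f$ at $M$ points at once, a task whose algorithmic side was developed in the early 1970s \cite{BM71, Fid72, BM74}. For a general $f$ of degree $d$, both ends of the range have been understood since 1973. Paterson and Stockmeyer \cite{PS73} proved that one point costs $\Theta(\sqrt d)$ operations. Strassen's degree bound \cite{Str73a} shows that $M$ points cost at least $M\log_2d$, which fast multipoint evaluation matches up to a constant for $M\geq d$. In between, the best lower bound we know of is the larger of the two. For $M\approx\sqrt d$, it leaves open whether all $M$ points together cost more than $\log d$ times a single one.

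A similar gap appears for several different polynomials. The \emph{direct sum conjecture} predicts that the nonscalar complexities of problems in disjoint variables add up. It originates with Strassen \cite{Str73b} and has mostly been studied for systems of quadratic forms (e.g.~\cite{FW84, Bsh98}). Its exact form fails for tensor rank \cite{Shi19}, and its analogue for Boolean circuits fails by large factors \cite{Uhl74}. For $d$ independent general polynomials of degree $d$, each evaluated at its own point, the prediction is of order $d^{3/2}$. The classical methods give only $d\log d$.

Both gaps have the same cause. A circuit with $s$ nonscalar operations and at most $s$ inputs contains $O(s^2)$ constants, and the bound of \cite{PS73} compares this number with the number of coefficients to be produced. The later bounds for specific polynomials (e.g.~\cite{Str74, HS80}) rest on the same count. The circuits we need to exclude have far more constants than there are coefficients, so the count says nothing about them.

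Our method starts from the shape of the tangent space of a circuit. All first order variations of the output, as the constants move, are quadratic expressions in one space $U$ of $O(s)$ functions. Counting parameters amounts to estimating the dimension of $U^2$. We instead estimate the ranks of the multiplication maps $S^mU\to U^m$, with $m$ as large as the number of points. Dimensions of spans of many products were introduced to complexity theory by Shoup and Smolensky \cite{SS97}, who applied them to the constants of linear circuits of small depth. Related counts underlie the constructions of elusive functions in \cite{Raz10, Nar26}. Here the products are taken in the tangent space, which makes the depth irrelevant, and Macaulay's theorem lets us combine problems of different sizes without loss.

We call polynomials \emph{general} if all of their coefficients, taken together, are algebraically independent over $\QQ$. Our main result closes both gaps.

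\begin{theorem}
\label{thm:main}
Let $f_1,\dots,f_N\in\CC[x]$ be general polynomials of degrees $d_1,\dots,d_N\geq2$, and let $M_1,\dots,M_N\geq1$. Let $L$ be the nonscalar complexity of computing all $f_i(x_{i,\mu})$ for $1\leq i\leq N$ and $1\leq\mu\leq M_i$, where the $x_{i,\mu}$ are distinct variables. Then
\[
\frac1{20}\sum_{i=1}^N\Bigl(\sqrt{d_iM_i}+M_i\log_2d_i\Bigr)\ \leq\ L\ \leq\ C\sum_{i=1}^N\Bigl(\sqrt{d_iM_i}+M_i\log_2d_i\Bigr),
\]
where $C$ is an absolute constant. The upper bound holds for all polynomials of these degrees.
\end{theorem}

For instance, one general polynomial at $\sqrt d$ points costs $\Theta(d^{3/4})$, whereas $\sqrt d$ different ones at one point each cost $\Theta(d)$. The circuits may use divisions, arbitrary complex constants and arbitrary depth. We stress that the lower bounds concern general polynomials, as in \cite{PS73}, and not explicit ones.

In Section~\ref{sec:product} we prove an inequality for spaces of functions on a finite grid (Theorem~\ref{thm:product}). In Section~\ref{sec:tangent} we apply it to circuits and obtain an additive lower bound in terms of transcendence degrees (Theorem~\ref{thm:trdeg}). Theorem~\ref{thm:main} follows in Subsection~\ref{subsec:points}. Subsections~\ref{subsec:sums} and~\ref{subsec:comp} treat direct sums of multivariate polynomials and compositions.

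Finally, the argument does not depend on the gates being multiplications. In Subsection~\ref{subsec:gates} we extend it to arbitrary piecewise smooth gates. This determines, up to a constant, how many ReLU neurons are needed for almost every sum of univariate linear splines.

\section{Preliminaries \& notation}
\label{sec:prelim}

Throughout, $\KK$ is $\RR$ or $\CC$. For a linear subspace $U$ of a commutative $\KK$-algebra, $U^m$ is the span of all products of $m$ elements of $U$, and $U^0=\KK\cdot1$. The algebra of functions on a finite set $X$ is denoted by $\KK^X$. For $U\subset\KK^X$ and $Y\subset X$, we write $U_Y\subset\KK^Y$ for the space of restrictions.

A \emph{circuit} with $n$ inputs and $s$ gates is a sequence $z_0=1$, $z_1=x_1,\dots,z_n=x_n$, $z_{n+1},\dots,z_{n+s}$, where
\begin{equation}
\label{eq:circuit}
z_{n+j}=\varphi_j(u_j,v_j),\qquad u_j=\sum_{l<n+j}a_{jl}z_l,\qquad v_j=\sum_{l<n+j}b_{jl}z_l.
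\end{equation}
It \emph{computes} every linear combination $\sum_lc_lz_l$. The scalars $a_{jl}$, $b_{jl}$, $c_l$ are the \emph{weights}. Except in Subsection~\ref{subsec:gates}, the $z_l$ lie in $\CC(x_1,\dots,x_n)$ and each gate $\varphi_j(u,v)$ is either $uv$ or $u/v$. The \emph{nonscalar complexity} $L(F_1,\dots,F_q)$ is the least number of gates in such a circuit computing all of $F_1,\dots,F_q$.

In fixed degrees, the coefficient vectors with $L\leq s$ form a constructible set defined over $\QQ$. Hence a lower bound for general polynomials holds on a dense Zariski open set of polynomials, and in particular for some polynomials with integer coefficients.

We use the degree bound in the following form.

\begin{theorem}[{\cite{Str73a}, \cite[Chapter 8]{BCS97}}]
\label{thm:degree}
If a fiber of the polynomial map $(F_1,\dots,F_q)\colon\CC^n\to\CC^q$ consists of exactly $D$ points, $1\leq D<\infty$, then $L(F_1,\dots,F_q)\geq\log_2D$.
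\end{theorem}

We also use the standard fast algorithms for polynomials with variable coefficients \cite[Chapters 2 and 3]{BCS97}. Multiplication of polynomials of degree at most $k$ costs $O(k)$ nonscalar operations. So does division with remainder of such a polynomial by a monic one, and so does inversion, modulo $T^k$, of a power series in $T$ with constant term $1$. Expanding $\prod_{\mu=1}^k(T-x_\mu)$, and evaluating a polynomial of degree less than $k$ at $x_1,\dots,x_k$, both cost $O(k\log 2k)$.

Macaulay's theorem (\cite{Mac27}, \cite[Section 4.2]{BH98}) states that the Hilbert function of a standard graded algebra satisfies $h(m+1)\leq h(m)^{\langle m\rangle}$ for $m\geq1$. The function $a\mapsto a^{\langle m\rangle}$ is strictly increasing and sends $\binom{\tau+m}{m}$ to $\binom{\tau+m+1}{m+1}$. For the algebra $\bigoplus_mU^m$, this means that lower bounds propagate to smaller degrees.

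\begin{lemma}[Macaulay]
\label{lem:macaulay}
Let $U\subset\KK^X$ be a subspace and $\tau\geq0$ an integer. If $\dim U^m\geq\binom{\tau+m}{m}$ holds for $m=m_0$, then it holds for all $0\leq m\leq m_0$.
\end{lemma}

Let $\Der(\CC)$ be the complex vector space of $\QQ$-derivations $\CC\to\CC$. We extend each $\delta\in\Der(\CC)$ to $\CC(x_1,\dots,x_n)$ by $\delta x_i=0$, so that it acts on a polynomial coefficientwise. We set
\[
D(F):=\{\delta F\mid\delta\in\Der(\CC)\}.
\]
In characteristic zero, a derivation may be prescribed freely on a transcendence basis, and it extends uniquely to algebraic extensions. Therefore, for polynomials $f_1,\dots,f_N$, the space of all tuples $(\delta f_1,\dots,\delta f_N)$ has dimension equal to the transcendence degree over $\QQ$ of the set of their coefficients.

\section{The product inequality}
\label{sec:product}

In this section we fix nonempty finite sets $A_1,\dots,A_N$ of cardinalities $t_1,\dots,t_N$, the \emph{grid} $X=A_1\times\dots\times A_N$, and a subspace $U\subset\KK^X$. For $1\leq i\leq N+1$, a \emph{face of level $i$} is a subset of $X$ obtained by fixing the first $i-1$ coordinates. A face $Y$ of level $i\leq N$ is the disjoint union of the faces $Y_\alpha:=\{y\in Y\mid y_i=\alpha\}$, $\alpha\in A_i$, which have level $i+1$.

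\begin{definition}
We say that $U^2$ \emph{separates} $X$ if for every face $Y$ of level $i\leq N$ and every $\alpha\in A_i$, some element of $U^2$ vanishes on $Y\setminus Y_\alpha$ and has no zero on $Y_\alpha$.
\end{definition}

\begin{example}
\label{ex:sharp}
Arrange the elements of each $A_i$ in a square array of side $\ceil{\sqrt{t_i}}$. Let $U$ be spanned by the indicator functions of the rows and columns of all these arrays, viewed as functions on $X$. Then $U^2$ contains every function of a single coordinate, so it separates $X$, and $\dim U\leq2\sum_i\ceil{\sqrt{t_i}}$.
\end{example}

A count of dimensions in $U^2$ leaves room for spaces of dimension about $(\sum_it_i)^{1/2}$. We show that Example~\ref{ex:sharp} is in fact optimal up to a constant.

\begin{theorem}
\label{thm:product}
If $t_1\geq\dots\geq t_N$ and $U^2$ separates $X$, then
\[
\dim U\ \geq\ 1+\frac13\sum_{i=1}^N\sqrt{t_i}-2N.
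\]
\end{theorem}

\begin{proof}
Let $Y$ be a face of level $i\leq N$, and for $\alpha\in A_i$ let $e_\alpha\in U_Y^2$ be a function with support exactly $Y_\alpha$. The subspaces $e_\alpha U_Y^m\subset U_Y^{m+2}$ have pairwise disjoint supports, and $e_\alpha U_Y^m$ is isomorphic to $U_{Y_\alpha}^m$. Hence for all $m\geq0$,
\begin{equation}
\label{eq:fiber}
\dim U_Y^{m+2}\ \geq\ \sum_{\alpha\in A_i}\dim U_{Y_\alpha}^m.
\end{equation}

Put $r_i:=\floor{\sqrt{t_i}/3}-1$. This sequence is nonincreasing, and $r_i>\sqrt{t_i}/3-2$. Let $N'$ be the number of its positive terms. As $U\neq0$, there is nothing to prove if $N'=0$. Otherwise, for $i\leq N'$ we have $t_i\geq9(r_i+1)^2$, and we define
\[
\tau_i:=r_i+\dots+r_{N'},\qquad k_i:=\floor{\tau_i/r_i}\geq1.
\]
We also put $\tau_{N'+1}=k_{N'+1}=0$. Since the $r_i$ are nonincreasing, for all $i\leq N'$ we get
\begin{equation}
\label{eq:schedule}
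k_i-1=\floor{\tau_{i+1}/r_i}\leq k_{i+1}.
\end{equation}

We claim that every face $Y$ of level $i\leq N'+1$ satisfies
\begin{equation}
\label{eq:claim}
\dim U_Y^m\ \geq\ \binom{\tau_i+m}{m}\qquad\text{for all }0\leq m\leq2k_i.
\end{equation}
For $i=m=1$ this reads $\dim U\geq1+\tau_1$, which implies the theorem.

We prove \eqref{eq:claim} by descending induction on $i$. For $i=N'+1$ only $m=0$ occurs, and both sides equal $1$. Let $i\leq N'$ and write $r,\tau,k$ for $r_i,\tau_i,k_i$. By \eqref{eq:schedule}, the induction hypothesis applies to each $Y_\alpha$ in degree $2k-2$. So \eqref{eq:fiber} gives
\[
\dim U_Y^{2k}\ \geq\ 9(r+1)^2\binom{\tau-r+2k-2}{2k-2}.
\]
By Lemma~\ref{lem:macaulay}, it is enough to prove \eqref{eq:claim} for $m=2k$. It thus remains to show that the ratio
\[
\rho:=\binom{\tau+2k}{2k}\Big/\binom{\tau-r+2k-2}{2k-2}
=\Bigl(1+\frac{\tau}{2k}\Bigr)\Bigl(1+\frac{\tau}{2k-1}\Bigr)\prod_{j=1}^{2k-2}\Bigl(1+\frac{r}{\tau-r+j}\Bigr)
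\]
is at most $9(r+1)^2$. Recall that $kr\leq\tau<(k+1)r$. If $k=1$, then $\rho\leq(1+r)(1+2r)\leq2(r+1)^2$. If $k\geq2$, then $k+1\leq2k-1$, so each of the first two factors is at most $1+r$. Every other factor is at most $1+\frac1{k-1}$, so their product is at most $\exp(2)<9$.
\end{proof}

\begin{corollary}
\label{cor:product}
Let $t_1,\dots,t_N$ be arbitrary. If $U^2$ contains all functions on $X$ that depend on a single coordinate, then $\dim U\geq1+\frac13\sum_i\sqrt{t_i}-2N$.
\end{corollary}

\begin{proof}
Such a space $U^2$ separates $X$ for every ordering of the factors, so we may sort them.
\end{proof}

\begin{remark}
Iterating \eqref{eq:fiber} alone gives $\binom{\dim U+2k-1}{2k}\geq t_1\cdots t_k$ for $k\leq N$, and so
\[
\dim U\ \geq\ \tfrac{2k}{\mathrm e}(t_1\cdots t_k)^{1/(2k)}-2k.
\]
This is a count in the style of \cite{SS97}, and it suffices when all $t_i$ are equal. For $\sqrt{t_i}\approx a/i$, however, it gives only $O(a)$, while Theorem~\ref{thm:product} gives $\Omega(a\log N)$ for large $a$. Lemma~\ref{lem:macaulay} removes this loss, because it lets us treat each factor in its own degree $2k_i$.
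\end{remark}

\section{Tangent spaces of circuits}
\label{sec:tangent}

\subsection{First order variations}

Consider a circuit \eqref{eq:circuit} with output $F=\sum_lc_lz_l$, whose values $z_l$ lie in a commutative $\KK$-algebra $R$. Let $p_j,q_j\in R$ be the two partial derivatives of $\varphi_j$ at $(u_j,v_j)$. For a multiplication they are $v_j$ and $u_j$, and for a division they are $1/v_j$ and $-u_j/v_j^2$. Given scalars $\dot a_{jl}$, $\dot b_{jl}$, $\dot c_l$, we define $\dot z_0=\dots=\dot z_n=0$ and
\begin{equation}
\label{eq:variation}
\begin{aligned}
\dot z_{n+j}&:=p_j\sum_{l<n+j}(\dot a_{jl}z_l+a_{jl}\dot z_l)+q_j\sum_{l<n+j}(\dot b_{jl}z_l+b_{jl}\dot z_l),\\
\dot F&:=\sum_l(\dot c_lz_l+c_l\dot z_l).
\end{aligned}
\end{equation}
We call the space of all resulting $\dot F$ the \emph{tangent space} of the circuit. The next lemma is the reverse chain rule, as used by Baur and Strassen \cite{BS83}, applied to the weights.

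\begin{lemma}
\label{lem:tangent}
The tangent space of a circuit with $n$ inputs and $s$ gates is contained in $U^2$ for some subspace $U\subset R$ with $1\in U$ and $\dim U\leq1+n+3s$.
\end{lemma}

\begin{proof}
Let $V$ be the span of $z_0,\dots,z_{n+s}$. The column vector $\zeta=(\dot z_{n+j})_{j=1}^s$ satisfies $\zeta=B\zeta+w$. Here $w_j\in p_jV+q_jV$, and $B$ is a strictly lower triangular matrix over $R$ that does not depend on $\dot a,\dot b,\dot c$. Put
\[
(\gamma_1,\dots,\gamma_s):=(c_{n+1},\dots,c_{n+s})(I-B)^{-1}.
\]
Then $\dot F=\sum_l\dot c_lz_l+\sum_j\gamma_jw_j$. We may therefore take for $U$ the span of $V$ and the $2s$ elements $\gamma_jp_j$, $\gamma_jq_j$.
\end{proof}

\begin{corollary}
\label{cor:derivation}
For every $F\in\CC(x_1,\dots,x_n)$ there is a subspace $U\subset\CC(x_1,\dots,x_n)$ with $1\in U$, $\dim U\leq1+n+3L(F)$ and $D(F)\subset U^2$.
\end{corollary}

\begin{proof}
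Take an optimal circuit for $F$ and apply $\delta\in\Der(\CC)$ to \eqref{eq:circuit}. The elements $\delta z_l$ and $\delta F$ satisfy \eqref{eq:variation} with $\dot a=\delta a$, $\dot b=\delta b$, $\dot c=\delta c$. Hence $D(F)$ lies in the tangent space.
\end{proof}

\subsection{An additive transcendence degree bound}

\begin{theorem}
\label{thm:trdeg}
For $1\leq i\leq N$, let $f_i$ be a complex polynomial in $n_i\geq1$ variables whose coefficients have transcendence degree $t_i$ over $\QQ$. Assume that all coefficients together have transcendence degree $\sum_it_i$. Let $M_i\geq1$, and let
\[
F:=\sum_{i=1}^N\sum_{\mu=1}^{M_i}f_i(x_{i,\mu}),
\]
where the $x_{i,\mu}$ are disjoint tuples of variables, $n:=\sum_in_iM_i$ variables in total. Then
\[
9L(F)+10n\ \geq\ \sum_{i=1}^N\sqrt{t_iM_i}.
\]
\end{theorem}

\begin{proof}
We have $\dim D(f_i)=t_i$. By the assumption, $\delta\mapsto(\delta f_1,\dots,\delta f_N)$ maps onto $\bigoplus_iD(f_i)$. Thus
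\begin{equation}
\label{eq:powersums}
\sum_{\mu=1}^{M_i}g(x_{i,\mu})\in D(F)\qquad\text{for every $i$ and every }g\in D(f_i).
\end{equation}
Let $U$ be as in Corollary~\ref{cor:derivation}, and let $\Delta\neq0$ be a common denominator of its elements.

Put $q_i:=\floor{t_i/M_i}$. For each pair $(i,\mu)$ we choose a list $A_{i,\mu}$ of $\max(1,q_i)$ points of $\CC^{n_i}$, subject to two conditions:
\begin{enumerate}
\item if $q_i\geq1$, then evaluation at the $M_iq_i$ points of $A_{i,1},\dots,A_{i,M_i}$ maps $D(f_i)$ onto $\CC^{M_iq_i}$;
\item $\Delta$ has no zero on the grid $X:=\prod_{i,\mu}A_{i,\mu}\subset\CC^n$.
\end{enumerate}
Both are Zariski open conditions on the chosen points. The first can be met because $M_iq_i\leq t_i$ and point evaluations span the dual of $D(f_i)$. The second requires finitely many nonzero polynomials not to vanish. So they can be met simultaneously.

By (2), evaluation is an algebra homomorphism $\CC[x][1/\Delta]\to\CC^X$. Let $U_X$ be the image of $U$. Suppose that $q_i\geq1$ and $\alpha\in A_{i,\mu}$. By (1), some $g\in D(f_i)$ equals $1$ at $\alpha$ and vanishes at all other points of $A_{i,1},\dots,A_{i,M_i}$. On $X$, the function \eqref{eq:powersums} is then the indicator function of $x_{i,\mu}=\alpha$. If $q_i=0$, then every function of the coordinate $x_{i,\mu}$ is constant, and $1\in U$. Hence $U_X^2$ contains all functions of a single coordinate.

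The grid has $\sum_iM_i\leq n$ factors, and $\sqrt{|A_{i,\mu}|}\geq\sqrt{t_i/M_i}-1$. Corollary~\ref{cor:product} yields
\[
n+3L(F)\ \geq\ \frac13\sum_iM_i\Bigl(\sqrt{t_i/M_i}-1\Bigr)-2\sum_iM_i\ \geq\ \frac13\sum_i\sqrt{t_iM_i}-\frac73n.\qedhere
\]
\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{Evaluation at many points}
\label{subsec:points}

We begin with the upper bound. It combines the baby steps and giant steps of \cite{PS73} with reduction modulo the vanishing polynomial of the points \cite{Fid72, BM74}. These devices are standard, and we claim no novelty for the algorithm.

\begin{proposition}
\label{prop:upper}
For every $f\in\CC[T]$ of degree $d\geq2$ and every $M\geq1$, we have
\[
L\bigl(f(x_1),\dots,f(x_M)\bigr)=O\bigl(\sqrt{dM}+M\log d\bigr).
\]
\end{proposition}

\begin{proof}
First let $M\leq d$, and put $b:=\lceil\sqrt{dM}\rceil$. We compute $P:=\prod_\mu(T-x_\mu)$ with $O(M\log2M)$ operations. Write $1/P=\sum_{u\geq1}h_uT^{-u}$, so that $h_u=0$ for $u<M$ and $h_M=1$. One power series inversion gives $h_1,\dots,h_{b+M}$ with $O(b)$ operations.

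Let $g=\sum_{a\leq b}g_aT^a$ have constant coefficients. The part of $g/P$ with negative exponents is
\[
\frac{g\bmod P}{P}=\sum_{u\geq1}\eta_uT^{-u},\qquad\text{where }\eta_u=\sum_{a\leq b}g_ah_{a+u}.
\]
The values $\eta_1,\dots,\eta_M$ are linear combinations of known quantities, so they are free. After multiplication by $P$, the terms with $u>M$ contribute only negative powers of $T$. Thus $g\bmod P$ is the polynomial part of $P\sum_{u\leq M}\eta_uT^{-u}$, and it costs $O(M)$ operations.

Now write $f=\sum_{j=0}^{J}g^{(j)}T^{bj}$, where $\deg g^{(j)}<b$ and $J=\floor{d/b}\leq\sqrt{d/M}$. We reduce $T^b$ and all $g^{(j)}$ modulo $P$ as above, and apply Horner's rule modulo $P$. This gives $f\bmod P$ with $O((J+1)M)=O(\sqrt{dM})$ further operations. Evaluating this remainder at $x_1,\dots,x_M$ costs $O(M\log2M)=O(M\log d)$.

If $M>d$, we split the points into $\ceil{M/d}$ groups of at most $d$ points. Each group costs $O(d\log d)$.
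\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the upper bound, apply Proposition~\ref{prop:upper} to each $f_i$.

For the lower bound, let $n=\sum_iM_i$. A general fiber of the map $(x_{i,\mu})\mapsto(f_i(x_{i,\mu}))$ has $\prod_id_i^{M_i}$ points. By Theorem~\ref{thm:degree},
\[
L\ \geq\ \sum_iM_i\log_2d_i\ \geq\ n.
\]
A circuit computing all $f_i(x_{i,\mu})$ also computes their sum. So Theorem~\ref{thm:trdeg}, with $t_i=d_i+1$, gives
\[
19L\ \geq\ 9L+10n\ \geq\ \sum_i\sqrt{d_iM_i}.
\]
Adding the two estimates proves the claim.
\end{proof}

\subsection{Direct sums}
\label{subsec:sums}

With all $M_i=1$, Theorem~\ref{thm:main} says that nonscalar complexity is additive on general univariate polynomials, up to an absolute constant. This remains true when only the sum of the values is required, and it extends to several variables.

\begin{theorem}
\label{thm:sums}
Let $f_1,\dots,f_N$ be general polynomials in disjoint sets of variables, where $f_i$ has degree $d_i\geq2$ and $n_i\geq1$ variables. Then
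\[
L(f_1+\dots+f_N)\ \geq\ \frac1{29}\sum_{i=1}^N\binom{n_i+d_i}{d_i}^{1/2}.
\]
Suppose further that for each $i$, either $n_i\leq\kappa$, or $d_i$ is even and $d_i\leq\kappa$. Then
\[
c_\kappa\sum_iL(f_i)\ \leq\ L(f_1+\dots+f_N)\ \leq\ L(f_1,\dots,f_N)\ \leq\ \sum_iL(f_i),
\]
where $c_\kappa>0$ depends only on $\kappa$.
\end{theorem}

\begin{proof}
Put $F=\sum_if_i$ and $n=\sum_in_i$. We first check that $n\leq2L(F)$. In an optimal circuit, each $u_j$ and each $v_j$ is the sum of a linear form in the inputs, a constant, and a combination of earlier gates. Let $\xi\in\CC^n$ be annihilated by these $2L(F)$ linear forms. By induction, the directional derivative $\partial_\xi$ annihilates all gates, so $\partial_\xi F$ is constant. The quadratic part of $F$ is nondegenerate, hence $\xi=0$. Thus $n\leq2L(F)$, and the first claim follows from Theorem~\ref{thm:trdeg} with $M_i=1$.

For the second claim, let $f$ be any polynomial of degree $d$ in $\nu$ variables, and let $t=\binom{\nu+d}{d}$. It suffices to show that $L(f)=O_\kappa(\sqrt t)$ in both cases.

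Suppose that $\nu\leq\kappa$, and let $b=\lceil\sqrt{d+1}\rceil$. The monomials $x^\beta$ and $x^{b\beta}$ for $\beta\in\{0,\dots,b-1\}^\nu$ cost at most one multiplication each. We have $f=\sum_\beta x^{b\beta}g_\beta$, where each $g_\beta$ is a linear combination of monomials of the first kind. Since $t\geq(d+1)^\nu/\nu!$, we get $L(f)\leq3b^\nu\leq3\cdot2^\nu\sqrt{\nu!\,t}$.

Suppose that $d\leq\kappa$ is even. There are at most $(\nu+1)^{d/2}$ monomials of degree at most $d/2$, and $f$ is a quadratic form in them. Since $t\geq(\nu+1)^d/d!$, we get $L(f)\leq2(\nu+1)^{d/2}\leq2\sqrt{d!\,t}$.
\end{proof}

\subsection{Compositions}
\label{subsec:comp}

Costs also add up when the polynomials are applied one after another. There is now only one variable, and the grid is a tree of preimages. For $N$ polynomials of degree $d$, counting parameters and the degree bound give $\Omega(\sqrt{Nd}+N\log d)$. The correct order is $N\sqrt d$.

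\begin{theorem}
\label{thm:comp}
Let $f_1,\dots,f_N\in\CC[x]$ be general polynomials of degrees $d_1\geq\dots\geq d_N\geq2$. Then
\[
L(f_1\circ\dots\circ f_N)\ \geq\ \frac1{18}\sum_{i=1}^N\sqrt{d_i},
\]
and this is optimal up to an absolute constant.
\end{theorem}

\begin{proof}
Optimality follows from Proposition~\ref{prop:upper} with $M=1$. Put $y_N:=x$ and $y_{i-1}:=f_i(y_i)$, so that $F:=y_0$ is the composition. By the chain rule,
\[
\delta F=\sum_{i=1}^Nw_i\cdot(\delta f_i)(y_i),\qquad\text{where }w_i:=f_1'(y_1)\cdots f_{i-1}'(y_{i-1}).
\]
As the $f_i$ are general, $D(F)$ contains $w_i\,g(y_i)$ for every $i$ and every polynomial $g$ of degree at most $d_i$.

Let $U$ be as in Corollary~\ref{cor:derivation}. Choose $c\in\CC$ such that $X:=F^{-1}(c)$ contains no zero of $F'$ and no pole of an element of $U$. Each $w_i$ divides $F'$, so it has no zero on $X$. Also, each value taken by $y_{i-1}$ on $X$ has $d_i$ distinct preimages under $f_i$. Numbering these preimages identifies $X$ with a grid whose factors have sizes $d_1,\dots,d_N$. Its faces of level $i$ are the subsets on which $y_1,\dots,y_{i-1}$ take prescribed values.

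On such a face, $y_i$ takes $d_i$ values. We may choose $g$ of degree $d_i-1$ vanishing at all of them except any given one. The functions $w_i\,g(y_i)$ then show that the square of the restriction of $U$ separates $X$. Theorem~\ref{thm:product} gives $1+3L(F)\geq\frac13\sum_i\sqrt{d_i}-2N$, that is,
\[
9L(F)+6N+3\ \geq\ \sum_i\sqrt{d_i}.
\]
Finally, $L(F)\geq N\geq1$ by Theorem~\ref{thm:degree}.
\end{proof}

\subsection{Arbitrary gates}
\label{subsec:gates}

We now work over $\RR$. We call a partially defined function $\varphi$ on $\RR^2$ \emph{piecewise smooth} if its graph is covered by the graphs of countably many $C^\infty$ functions on open subsets of $\RR^2$, its \emph{branches}. Examples are multiplication, division, roots, $\exp$, $\log$, the sign and floor functions, and the ReLU gate $\max(u,0)$. We fix any countable set of piecewise smooth gates and allow them in \eqref{eq:circuit}. This model includes feedforward neural networks of any depth, with all skip connections.

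\begin{theorem}
\label{thm:gates}
Let $A_1,\dots,A_N\subset\RR$ be nonempty finite sets of sizes $t_1,\dots,t_N$. For Lebesgue almost all $(f_1,\dots,f_N)\in\prod_i\RR^{A_i}$, every circuit whose output equals $\sum_if_i(x_i)$ on $X=\prod_iA_i$ has at least $\frac19\sum_i\sqrt{t_i}-N$ gates.
\end{theorem}

\begin{proof}
Let $W\subset\RR^X$ be the space of all sums $\sum_if_i(x_i)$. The map $\prod_i\RR^{A_i}\to W$ is a linear surjection. So it suffices to show, for each $s<\frac19\sum_i\sqrt{t_i}-N$, that the elements of $W$ computed with $s$ gates form a null set in $W$.

Choose the $s$ gates, and choose one branch for each gate and each point of $X$. There are countably many such choices, and every circuit defined on $X$ follows one of them. Running the circuit with the chosen branches defines a $C^\infty$ map $\Phi\colon\Omega\to\RR^X$ on an open set $\Omega$ of weights. At any $\omega\in\Omega$, the image of $d\Phi_\omega$ is the tangent space \eqref{eq:variation} for $R=\RR^X$. By Lemma~\ref{lem:tangent}, it lies in some $U^2$ with
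\[
\dim U\leq1+N+3s<1+\tfrac13\textstyle\sum_i\sqrt{t_i}-2N.
\]
By Corollary~\ref{cor:product}, it does not contain $W$.

Choose a complement $W'$ of $W$ together with a basis, and write $\Phi=(\Phi_1,\Phi_2)\colon\Omega\to W\oplus W'$. For a set $I$ of coordinates of $\Phi_2$, let $Z_I$ be the set of points where these coordinates vanish and have independent differentials. It is a submanifold of $\Omega$. Suppose that $\Phi(\omega)\in W$. Choose $I$ maximal such that the differentials are independent at $\omega$. Then $\omega\in Z_I$ and $T_\omega Z_I=\ker(d\Phi_2)_\omega$. On this subspace $d\Phi_\omega$ agrees with $(d\Phi_1)_\omega$, which therefore does not map it onto $W$. Thus $\Phi(\omega)$ is a critical value of one of the finitely many maps $\Phi_1|_{Z_I}\colon Z_I\to W$. By Sard's theorem, $\Phi(\Omega)\cap W$ is a null set.
\end{proof}

Sums of univariate splines are the building blocks of Kolmogorov--Arnold networks. The cost of simulating these by deep ReLU networks is raised in \cite[Section 3.2]{WSLH24}. For one such block with linear splines, we obtain the order of the number of neurons.

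\begin{corollary}
Let $f_i$ be continuous piecewise linear functions on $[0,1]$ with prescribed sets of $t_i\geq324$ nodes, endpoints included. For almost all choices of the values at the nodes, the least number of neurons in a ReLU network of any depth that represents $\sum_if_i(x_i)$ on $[0,1]^N$ is $\Theta(\sum_i\sqrt{t_i})$, with absolute constants.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:gates} gives the lower bound $\frac1{18}\sum_i\sqrt{t_i}$. By \cite[Section 3]{DDFHP22}, a continuous piecewise linear function on $[0,1]$ with $t$ breakpoints is represented by a ReLU network with two hidden layers of width $O(\sqrt t)$. We use one such network for each $f_i$.
\end{proof}

\section{Future directions}

\subsection{Exact additivity}

Our estimates lose constant factors, so they do not decide the direct sum conjecture in its exact form.

\begin{question}[the constant]
Let $f_1,\dots,f_N$ be general univariate polynomials of degree $d$ in distinct variables. Does $L(f_1,\dots,f_N)/\sum_iL(f_i)$ tend to $1$ as $d\to\infty$, uniformly in $N$?
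\end{question}

\subsection{Extending the method}

The hypotheses of Theorems~\ref{thm:sums} and~\ref{thm:comp} come from the proofs, and we do not know whether they are needed.

\begin{question}[other formats]
Does the second part of Theorem~\ref{thm:sums} hold with an absolute constant, for all degrees and numbers of variables? Does Theorem~\ref{thm:comp} hold when the degrees are not ordered?
\end{question}

Theorem~\ref{thm:product} and its proof make sense over every field. The passage to tangent spaces, on the other hand, needs coefficients that can vary in families.

\begin{question}[small coefficients]
Do most polynomials of degree $d$ with coefficients in $\{0,1\}$ require $\sqrt{dM}/(\log d)^{O(1)}$ nonscalar operations at $M\leq d$ points? Does the same bound hold for the number of AND gates needed for $M$ lookups in a random table of $d$ bits?
\end{question}

\begin{thebibliography}{DDFHP22}

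\bibitem[BCS97]{BCS97}
P.~B\"urgisser, M.~Clausen, and M.~A. Shokrollahi.
\emph{Algebraic Complexity Theory}. Springer, 1997.

\bibitem[Bel58]{Bel58}
E.~G. Belaga.
Some problems involved in the computation of polynomials.
\emph{Dokl. Akad. Nauk SSSR}, 123:775--777, 1958.

\bibitem[BH98]{BH98}
W.~Bruns and J.~Herzog.
\emph{Cohen--Macaulay Rings}. Cambridge University Press, revised edition, 1998.

\bibitem[BM71]{BM71}
A.~Borodin and I.~Munro.
Evaluating polynomials at many points.
\emph{Inform. Process. Lett.}, 1:66--68, 1971.

\bibitem[BM74]{BM74}
A.~Borodin and R.~Moenck.
Fast modular transforms.
\emph{J. Comput. System Sci.}, 8:366--386, 1974.

\bibitem[BS83]{BS83}
W.~Baur and V.~Strassen.
The complexity of partial derivatives.
\emph{Theoret. Comput. Sci.}, 22:317--330, 1983.

\bibitem[Bsh98]{Bsh98}
N.~H. Bshouty.
On the direct sum conjecture in the straight line model.
\emph{J. Complexity}, 14:49--62, 1998.

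\bibitem[DDFHP22]{DDFHP22}
I.~Daubechies, R.~DeVore, S.~Foucart, B.~Hanin, and G.~Petrova.
Nonlinear approximation and (deep) ReLU networks.
\emph{Constr. Approx.}, 55:127--172, 2022.

\bibitem[Fid72]{Fid72}
C.~M. Fiduccia.
Polynomial evaluation via the division algorithm: the fast Fourier transform revisited.
In \emph{Proc. 4th ACM Symposium on Theory of Computing}, pages 88--93, 1972.

\bibitem[FW84]{FW84}
E.~Feig and S.~Winograd.
On the direct sum conjecture.
\emph{Linear Algebra Appl.}, 63:193--219, 1984.

\bibitem[HS80]{HS80}
J.~Heintz and M.~Sieveking.
Lower bounds for polynomials with algebraic coefficients.
\emph{Theoret. Comput. Sci.}, 11:321--330, 1980.

\bibitem[Mac27]{Mac27}
F.~S. Macaulay.
Some properties of enumeration in the theory of modular systems.
\emph{Proc. London Math. Soc.}, 26:531--555, 1927.

\bibitem[Mot55]{Mot55}
T.~S. Motzkin.
Evaluation of polynomials and evaluation of rational functions.
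\emph{Bull. Amer. Math. Soc.}, 61:163, 1955.

\bibitem[Nar26]{Nar26}
A.~K. Narayanan.
Arithmetic circuit lower bounds from sumset expansion.
arXiv:2607.15848, 2026.

\bibitem[PS73]{PS73}
M.~S. Paterson and L.~J. Stockmeyer.
On the number of nonscalar multiplications necessary to evaluate polynomials.
\emph{SIAM J. Comput.}, 2:60--66, 1973.

\bibitem[Raz10]{Raz10}
R.~Raz.
Elusive functions and lower bounds for arithmetic circuits.
\emph{Theory Comput.}, 6:135--177, 2010.

\bibitem[Shi19]{Shi19}
Y.~Shitov.
Counterexamples to Strassen's direct sum conjecture.
\emph{Acta Math.}, 222:363--379, 2019.

\bibitem[SS97]{SS97}
V.~Shoup and R.~Smolensky.
Lower bounds for polynomial evaluation and interpolation problems.
\emph{Comput. Complexity}, 6:301--311, 1996/97.

\bibitem[Str73a]{Str73a}
V.~Strassen.
Die Berechnungskomplexit\"at von elementarsymmetrischen Funktionen und von Interpolationskoeffizienten.
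\emph{Numer. Math.}, 20:238--251, 1973.

\bibitem[Str73b]{Str73b}
V.~Strassen.
Vermeidung von Divisionen.
\emph{J. Reine Angew. Math.}, 264:184--202, 1973.

\bibitem[Str74]{Str74}
V.~Strassen.
Polynomials with rational coefficients which are hard to compute.
\emph{SIAM J. Comput.}, 3:128--149, 1974.

\bibitem[Uhl74]{Uhl74}
D.~Uhlig.
On the synthesis of self-correcting schemes from functional elements with a small number of reliable elements.
\emph{Mat. Zametki}, 15:937--944, 1974.

\bibitem[WSLH24]{WSLH24}
Y.~Wang, J.~W. Siegel, Z.~Liu, and T.~Y. Hou.
On the expressiveness and spectral bias of KANs.
arXiv:2410.01803, 2024.

\end{thebibliography}

\end{document}
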